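\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Lb}{\underline{L}}
\newcommand{\ab}{\underline{\alpha}}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ft}{\mathcal F^{\rm tan}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Fl}{\operatorname{Fl}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Yang-Mills-Higgs fields at and beyond the critical weight}
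\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Yang-Mills-Higgs equations in the domain of dependence of a ball of radius $R$ in $\mathbb R^3$, for data whose energy is finite only against the weight $(R-|x|)^\ga$. Wei, Yang and Yu proved inverse polynomial bounds for $\ga<1$, with constants exponential in the energy. We prove inverse polynomial bounds for every $\ga>0$, with constants polynomial in the energy. At the scale invariant value $\ga=1$ the only loss is a power of a logarithm. As an application we obtain pointwise decay in Minkowski space for arbitrarily large data with tails $F=O(|x|^{-2})$, $\phi=O(|x|^{-1})$, for any compact gauge group. In particular, nonabelian charges are allowed. The proof replaces the Gronwall argument of Eardley and Moncrief by a sublinear inequality. Its main ingredient is an $L^4$ estimate for the angular derivative of parallel transport along a light cone, in terms of the energy flux alone.
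\end{abstract}

\maketitle

\section{Introduction}

\subsection{Yang-Mills-Higgs equations}
Fix a compact Lie group $\mathbf G$, an invariant inner product on its Lie algebra $\mathfrak g$, and a unitary representation of $\mathbf G$ on a finite dimensional space $V$. We write $\langle\cdot,\cdot\rangle$ for the inner product of $\mathfrak g$ and for the real part of that of $V$. A $\mathfrak g$-valued $1$-form $A$ defines a covariant derivative $D=\nabla+A$ with curvature $F_{\mu\nu}=\pa_\mu A_\nu-\pa_\nu A_\mu+[A_\mu,A_\nu]$. The formula $\langle \xi,\varphi\times\psi\rangle=2\langle \xi\cdot\varphi,\psi\rangle$, $\xi\in\mathfrak g$, defines a skew-symmetric product $V\times V\to\mathfrak g$. On Minkowski space $(\mathbb R^{1+3},m)$, of signature $(-,+,+,+)$, the equations for $A$ and a $V$-valued field $\phi$ are
\begin{equation}\label{YMH}\tag{YMH}
D^\nu F_{\nu\mu}=J_\mu:=\phi\times D_\mu\phi,\qquad \Box_A\phi:=D^\mu D_\mu\phi=0 .
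\end{equation}

Global regularity for large data is due to Eardley and Moncrief \cite{EM}. Klainerman and Machedon \cite{KM} treated Yang-Mills data of finite energy, Chru\'sciel and Shatah \cite{CS} treated globally hyperbolic spacetimes, and Klainerman and Rodnianski \cite{KR} gave a gauge independent proof. The Eardley-Moncrief argument ends with Gronwall's inequality, so its bound for the curvature is exponential in the time and in the energy.

Decay has been proved under assumptions that keep this exponential under control. Glassey and Strauss \cite{GS} obtained local energy decay from the conformal energy. Conformal compactification gives pointwise decay for rapidly decaying data \cite{CPS,Ta}, and Georgiev and Schirmer \cite{GeS} studied large spherically symmetric fields. A charge produces a tail $F\sim|x|^{-2}$, which is invariant under scaling. Shu \cite{Shu} considered charged Yang-Mills fields of small amplitude. For the abelian Maxwell-Klein-Gordon system, where an explicit Coulomb field can be subtracted, charged solutions were treated by Lindblad and Sterbenz \cite{LS} for small data and by Yang and Yu \cite{YY} for large data.

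The closest work to ours is that of Wei, Yang and Yu \cite{WYY}. They bound solutions in the domain of dependence of a ball when the energy is finite against the weight $(R-|x|)^\ga$, $0<\ga<1$. From this they deduce decay in Minkowski space for large data with finite energy against $|x|^{\ga_1}$, where $\ga_1=2-\ga>1$. The value $\ga=\ga_1=1$ is scale invariant, and a tail $|x|^{-2}$ just fails to have finite energy at this value. Their nonabelian result therefore excludes charges, which they leave for later work. In this paper we remove the restriction $\ga<1$.

\subsection{Main results}
Smooth data have a smooth solution on their whole domain of dependence \cite{EM,CS}, so we state our results as estimates for smooth solutions. Let $L=\pa_t+\pa_{|x|}$ and $\Lb=\pa_t-\pa_{|x|}$, and let $e_1,e_2$ be orthonormal and tangent to the spheres. Put
\[
\alpha_i=F(L,e_i),\quad \ab_i=F(\Lb,e_i),\quad \rho=\tfrac12F(\Lb,L),\quad \sigma=F(e_1,e_2),\quad D_e\phi=(D_{e_1}\phi,D_{e_2}\phi).
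\]
We write $\cF=(F,D\phi)$, and $D^l$ stands for all spacetime covariant derivatives of order $l$. At $t=0$ these are determined by the data through the equations. For positive weights $p_\pm$ set
\[
[\cF]_{p_+,p_-}=p_+^{\frac32}p_-^{\frac12}\big(|\alpha|+|D_L\phi|\big)+p_+p_-\big(|\rho|+|\sigma|+|D_e\phi|\big)+p_+^{\frac12}p_-^{\frac32}\big(|\ab|+|D_{\Lb}\phi|\big).
\]
Let $\mathcal B_R=\{t=0,\ |x|<R\}$ and $\mathcal J^+(\mathcal B_R)=\{t\ge0,\ t+|x|<R\}$. On the latter set define
\[
v_*=R-t-|x|,\qquad f_\pm=\frac{R^2-(t\pm|x|)^2}{2R},\qquad\text{so that}\quad f_-\ge f_+\approx v_* .
\]
The data are measured by the scale invariant quantities
\[
I_k(\eta)=\int_{|y|\le R-\eta}\Big(R^{-1}|\phi|^2+\sum_{l\le k}(R-|y|)^{1+2l}|D^l\cF|^2\Big)(0,y)\,dy .
\]
Our first theorem assumes nothing about the behavior of the data at the boundary of the ball.

\begin{Thm}\label{thm:ball}
There are an absolute constant $N$ and a constant $C$, depending only on $\mathbf G$, $V$ and their inner products, with the following property. Let $(A,\phi)$ be a smooth solution of \eqref{YMH} on $\mathcal J^+(\mathcal B_R)$. Then at every point, with $I_k=I_k(v_*/3)$,
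\[
(f_+f_-)^{\frac12}|\phi|\le C\Big(\log\frac{3R}{v_*}+I_0\Big)^N\sqrt{I_1},\qquad
[\cF]_{f_+,f_-}\le C\Big(\log\frac{3R}{v_*}+I_0\Big)^N\sqrt{I_2}.
\]
\end{Thm}

\begin{Remark}
The powers of $f_\pm$ are optimal in terms of $I_2$, already for Maxwell fields. Indeed $\mathcal J^+(\mathcal B_R)$ is conformal to half of $\mathbb R\times\mathbb H^3$, and a fixed solution with compactly supported data can be moved to any point by an isometry of that space.
\end{Remark}

\begin{Remark}
Apply the theorem to the ball of radius $2+2t$ centered at $x$. If $\phi$ and $D^l\cF$, $l\le2$, are in $L^2(\mathbb R^3)$ at $t=0$, it follows that $\|\cF(t)\|_{L^\infty}$ grows at most like a fixed power of $t$. This replaces the exponential bound of \cite{EM}.
\end{Remark}

The energies used in \cite{WYY} are, with $O_{ij}=x_i\pa_j-x_j\pa_i$ and $k=1,2$,
\begin{align*}
\cE^R_{0,\ga}&=\int_{\mathcal B_R}(R-|x|)^\ga\big(|\alpha|^2+|D_L\phi|^2\big)+|\rho|^2+|\sigma|^2+|\ab|^2+|D_{\Lb}\phi|^2+|D_e\phi|^2+|\phi|^2\,dx,\\
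\cE^R_{k,\ga}&=\cE^R_{0,\ga}+\sum_{l_1+l_2\le k}\sum_{i,j}\int_{\mathcal B_R}\big(|D^{l_1}D_{O_{ij}}^{l_2}F|^2+|D^{l_1+1}D_{O_{ij}}^{l_2}\phi|^2\big)(R-|x|)^{\ga+2l_1}dx .
\end{align*}
The second theorem improves \cite[Theorem 1.1]{WYY} in the range of $\ga$ and in the constant.

\begin{Thm}\label{thm:gamma}
Let $\ga>0$ and let $(A,\phi)$ be a smooth solution on $\mathcal J^+(\mathcal B_R)$ with $\cE^R_{2,\ga}<\infty$.

\noindent{\rm (i)} With $N$ absolute and $C$ depending also on $R$ and $\ga$,
\[
(f_+f_-)^{\frac12}|\phi|+[\cF]_{f_+,f_-}\le C(1+\cE^R_{0,\ga})^N\sqrt{\cE^R_{2,\ga}}\;v_*^{-N\max\{\ga-1,0\}}\log^N\frac{3R}{v_*}.
\]
{\rm (ii)} If $\ga<1$ and $0<\ep<\frac{1-\ga}2$, then with $N=N(\ga,\ep)$ and $C$ depending also on $R,\ga,\ep$,
\[
(R-t)^{\frac{1+\ga}2}|\phi|+v_*^{\frac{1+\ga}2+\ep}(R-t)^{1-\ep}\big(|F|+|D\phi|\big)\le C(1+\cE^R_{0,\ga})^N\sqrt{\cE^R_{2,\ga}} .
\]
\end{Thm}

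\begin{Remark}
The cases $\ga\ge1$ of (i) lie outside the range of \cite{WYY}. Part (i) does not use the rotations $O_{ij}$, and for $\ga>1$ its exponent is not optimized. The rates in (ii) are those of \cite{WYY}, where the constant is exponential in $\cE^R_{0,\ga}$. For $\phi$ itself we use $\cE^R_{2,\ga}$, whereas \cite{WYY} uses $\cE^R_{1,\ga}$.
\end{Remark}

The third theorem concerns Minkowski space. Let $u_+=1+|t-|x||$, $v_+=1+t+|x|$, $\langle y\rangle=\sqrt{1+|y|^2}$ and
\[
\mathcal A(\lambda)=\int_{|y|\le\lambda}\Big(\langle y\rangle^{-1}|\phi|^2+\sum_{l\le2}\langle y\rangle^{1+2l}|D^l\cF|^2\Big)(0,y)\,dy .
\]

\begin{Thm}\label{thm:Mink}
With $C$ and $N$ of the same kind as in Theorem \ref{thm:ball}, every smooth solution of \eqref{YMH} on $[0,\infty)\times\mathbb R^3$ satisfies
\[
(u_+v_+)^{\frac12}|\phi|+[\cF]_{v_+,u_+}\le C\big(\log(1+v_+)+\mathcal A(100v_+)\big)^N .
\]
In particular, suppose that $|\phi|\le K\langle x\rangle^{-1}$ and $|D^l\cF|\le K\langle x\rangle^{-2-l}$ for $l\le 2$ at $t=0$, with $K$ arbitrary. Then, with $\Lambda=C(1+K^2)^N\log^N(1+v_+)$,
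\begin{gather*}
|\phi|\le \Lambda u_+^{-\frac12}v_+^{-\frac12},\qquad |\ab|+|D_{\Lb}\phi|\le\Lambda u_+^{-\frac32}v_+^{-\frac12},\\
|\rho|+|\sigma|+|D_e\phi|\le\Lambda u_+^{-1}v_+^{-1},\qquad |\alpha|+|D_L\phi|\le\Lambda u_+^{-\frac12}v_+^{-\frac32}.
\end{gather*}
\end{Thm}

\begin{Remark}
No symmetry, smallness or asymptotic form of the tail is assumed. For example, one may take zero electric field, $\phi=0$, and any smooth connection on $\mathbb R^3$ that is homogeneous of degree $-1$ for $|x|\ge1$. We know of no earlier pointwise decay result for general large nonabelian data of this kind. Slower tails are also covered: if $\mathcal A(\lambda)\les\lambda^{1-\ga_1}$ with $1-\frac1{2N}<\ga_1<1$, then $\|\cF(t)\|_{L^\infty}$ still decays like a power of $t$.
\end{Remark}

\begin{Remark}
Away from the light cone the rate for $\cF$ is the scale invariant rate $v_+^{-2}$, up to logarithms. Along outgoing cones we obtain $v_+^{-1/2}$ for $\ab$, up to logarithms. This is faster than the rate $v_+^{(1-\ga_1)/2+\ep}$ given in \cite{WYY} for $1<\ga_1<2$. It is slower than the rate $v_+^{-1}$ of linear waves, which we do not prove.
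\end{Remark}

\subsection{Strategy of the proof}
At the critical weight the natural geometry is $\mathbb R\times\mathbb H^3$. There the energy is conserved, and a point at distance $v_*$ from the boundary is reached in time $T\les\log(3R/v_*)$. A bound exponential in $T$ would lose a power of $v_*$ that depends on the size of the data. We therefore need a bound polynomial in $T$ and in the energy.

Let $M=\sup|\cF|$ over the past of a point. As in \cite{EM,KR,WYY}, we express $\cF$ as an integral over a backward light cone $\cN$. A small neighborhood of the vertex contributes at most $M/2$. We show that the rest of the cone contributes a power of $M$ \emph{less than one}, so that Gronwall's inequality is not needed. There are two steps.

First, the energy estimate for one time derivative of the solution is linear in $M$. A trace inequality then bounds all components of $\cF$ in $L^2(\cN)$ by a multiple of $M^{1/2}$. This disposes of the nonlinear terms.

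Second, the representation formula has an error term $Q$, which is quadratic in the angular derivative $a$ of parallel transport along the generators. The flux directly gives only $a\in L^2(S^2)$ and $Q\in L^1(S^2)$, which forces a full factor $M$. We prove that $a\in L^4(S^2)$ on average along the cone. The proof uses a div-curl system for $a$, and a damping term that keeps the constant polynomial.

Several tools are borrowed. The representation formula is that of \cite{KR}, written on $\mathbb R\times\mathbb H^3$, and the transport equation for $Q$ is from \cite{WYY}. Combining transport and Hodge systems on a null hypersurface with only the flux at hand is in the spirit of \cite{KR2}. The reduction of $F$ to scalar waves in Section \ref{sec:point} is a case of Penrose's spin lowering \cite{PR}. Theorem \ref{thm:gamma}(ii) uses weighted estimates from \cite{WYY}; the other results do not.

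\subsection{Outline of the paper}
Section \ref{sec:pre} sets up the geometry and proves an estimate for Hodge systems. Section \ref{sec:energy} contains the energy estimates, and Section \ref{sec:cone} the analysis on light cones. Theorems \ref{thm:ball}, \ref{thm:gamma} and \ref{thm:Mink} are proved in Sections \ref{sec:point}, \ref{sec:gamma} and \ref{sec:Mink}.

\section{Preliminaries and notations}\label{sec:pre}
Unless stated otherwise, implicit constants depend only on $\mathbf G$, $V$ and their inner products. Kato's inequality $|\pa|\psi||\le|D\psi|$ transfers the first order Sobolev, Hardy and trace inequalities to sections, and we use it without comment. The symbols $D_\om$, $\Delta_\om$, $\dv_\om$, $\curl_\om$ denote covariant operators on the unit sphere, $\mathcal D=(\dv_\om,\curl_\om)$, and $\|\cdot\|_p$ is the norm of $L^p(S^2,d\om)$.

We work with metrics $g=-d\tau^2+ds^2+r^2d\om^2$ on $\{\tau\ge0\}$ of three types:
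\[
\text{(M)}\ \ r=s,\qquad \text{(H)}\ \ r=\sinh s,\qquad \text{(X)}\ \ r^{-2}=\sinh^{-2}s+\cosh^{-2}\tau .
\]
Type (M) is flat and type (H) is $\mathbb R\times\mathbb H^3$. In each case
\begin{equation}\label{r}
\pa_\tau r\ge0,\qquad |\pa_\tau r|+|\pa_sr|\les(1+s^{-1})r .
\end{equation}
When working with $g$ we put $L=\pa_\tau+\pa_s$ and $\Lb=\pa_\tau-\pa_s$, and take null components and norms of tensors in the frame $\pa_\tau,\pa_s,e_1,e_2$, orthonormal for $g$. We define
\[
\cP\psi=r^{-1}\big(-D_\tau^2+D_s^2+r^{-2}\Delta_\om\big)(r\psi).
\]
Thus $\cP=\Box_A$ for (M) and $\cP=\Box_A+1$ for (H).

Given a positive function $f$ and a primitive $\zeta$ of $1/f$, introduce coordinates on Minkowski space by $\tau\pm s=\zeta(t\pm|x|)$. With $f_\pm=f(t\pm|x|)$,
\[
m=\Omega^2g,\qquad \Omega^2=f_+f_-,\qquad r=|x|/\Omega,\qquad \pa_\tau\pm\pa_s=f_\pm(\pa_t\pm\pa_{|x|}).
\]
We use three charts of this kind. Each maps the stated region onto $\{\tau\ge0\}$.
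\[
\begin{array}{lllll}
\text{chart}& f(z)&\zeta(z)&\text{region}&\text{type}\\ \hline
\text{ball}&(R^2-z^2)/(2R)&\log\frac{R+z}{R-z}&\mathcal J^+(\mathcal B_R)&\text{(H)}\\
\text{interior}&z&\log z&t\ge\langle x\rangle&\text{(H)}\\
\text{global}&\langle z\rangle&\operatorname{arsinh}z&t\ge0&\text{(X)}
\end{array}
\]
The divergence $\dv G=D^\nu G_{\nu\mu}dx^\mu$ of a $2$-form is multiplied by $\Omega^2$ on passing from $m$ to $g$, and $\cP(\Omega\psi)=\Omega^3\Box_A\psi$ with the flat $\Box_A$ on the right. Hence $(A,\hat\phi)$, with $\hat\phi=\Omega\phi$, solves
\begin{equation}\label{YMHg}
\dv F=\hat\phi\times D\hat\phi,\qquad \cP\hat\phi=0
\end{equation}
for the metric $g$. Since $|f'|\le1$, we have $|d\log\Omega|_g\les1$, and so
\begin{equation}\label{equiv}
|F|_g+|D\hat\phi|_g+|\hat\phi|\approx[\cF]_{f_+,f_-}+\Omega|\phi| .
\end{equation}
We drop the hat when only $g$ is in use.

Let $\kappa=0$ for (M) and $\kappa=1$ for (H). The Bianchi identity and the Weitzenb\"ock formula give, for solutions of \eqref{YMHg},
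\begin{equation}\label{wave}
\begin{split}
(\Box_A+2\kappa)F_{\mu\nu}&=2[F_{\mu\lambda},F_\nu{}^\lambda]+2D_\mu\phi\times D_\nu\phi+\phi\times(F_{\mu\nu}\cdot\phi),\\
(\Box_A+\kappa)D_\mu\phi&={\rm Ric}_\mu{}^\nu D_\nu\phi+2F_{\nu\mu}\cdot D^\nu\phi+J_\mu\cdot\phi .
\end{split}
\end{equation}
Consequently, for a Killing field $Z$,
\begin{equation}\label{Killing}
\cP D_Z\phi=Z^\mu\big(2F_{\nu\mu}\cdot D^\nu\phi+J_\mu\cdot\phi\big)+\nabla^\nu Z^\mu F_{\nu\mu}\cdot\phi .
\end{equation}
Let $\Ft=(\ab,\rho,\sigma,D_{\Lb}\phi,D_e\phi)$; these are all components of $\cF$ except $\alpha$ and $D_L\phi$. A contraction pairs $L$ with $\Lb$, and the first equation in \eqref{wave} is skew in $\mu,\nu$. So no product of two of the excluded components occurs, and we have the null condition of \cite{EM}:
\begin{equation}\label{null}
|[F_{\mu\lambda},F_\nu{}^\lambda]|+|D_\mu\phi\times D_\nu\phi|+|F_{\nu\mu}\cdot D^\nu\phi|\les|\cF||\Ft| .
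\end{equation}

The last preliminary is an estimate for $\mathcal D$ with explicit dependence on the curvature.

\begin{Lem}\label{lem:Hodge}
Consider a connection on $S^2$ with curvature $k\,d\om$, and let $\lambda\ge1+\|k\|_2$. If $c$ is a $\mathfrak g$-valued $1$-form and $\mathcal Dc=g_1+g_2$, then
\[
\|c\|_4\les\|g_1\|_{4/3}+\lambda^{-\frac12}\|g_2\|_2+\lambda^{\frac12}\|c\|_2 .
\]
\end{Lem}
\begin{proof}
In bounded parts of two stereographic charts, choose squares $\mathsf q$ of side $d=c_0/\lambda$ with bounded overlap, whose concentric halves cover $S^2$. Let $\chi$ be supported in $\mathsf q$, equal to $1$ on its half, with $|\nabla\chi|\les d^{-1}$. On $\mathsf q$ choose the gauge in which $A_1=0$, and $A_2=0$ on the left side. Then $\pa_1A_2=F_{12}$, so $\|A\|_{L^2(\mathsf q)}\le d\|F_{12}\|_{L^2(\mathsf q)}\les c_0$.

In these coordinates $\mathcal D$ is the flat covariant div-curl operator times a smooth positive factor. By the Hardy-Littlewood-Sobolev inequality, the $L^4$ norm of a compactly supported $1$-form in the plane is controlled by the $L^{4/3}$ norms of its divergence and curl. Applying this to $\chi c$ and using H\"older's inequality,
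\[
\|\chi c\|_{L^4}\les\|g_1\|_{L^{4/3}(\mathsf q)}+d^{\frac12}\|g_2\|_{L^2(\mathsf q)}+d^{-\frac12}\|c\|_{L^2(\mathsf q)}+c_0\|\chi c\|_{L^4}.
\]
For small $c_0$ the last term is absorbed. Take the $\ell^4$ norm over the squares and use $\ell^{4/3}\subset\ell^2\subset\ell^4$.
\end{proof}

\section{Energy estimates}\label{sec:energy}
Let $g$ be of type (H) or (X). Consider a region $\cU=\{0\le s\le s_*,\ 0\le\tau\le\Theta(s)\}$ with $|\Theta'|\le1$ and $\Theta(s_*)=0$. Let $\ell\ge\max\{1,s_*\}$ and $B=\{\tau=0,\ s\le\ell\}$. For a $\mathfrak g$-valued $2$-form $G$ and a $V$-valued field $\psi$, with $\Psi=r\psi$, the fluxes through the top of $\cU$ are
\begin{align*}
\Fl[G]&=\int_{\tau=\Theta}r^2\big((1+\Theta')|\alpha(G)|^2+(1-\Theta')|\ab(G)|^2+|\rho(G)|^2+|\sigma(G)|^2\big)\,dsd\om,\\
\Fl[\psi]&=\int_{\tau=\Theta}\big((1+\Theta')|D_L\Psi|^2+(1-\Theta')|D_{\Lb}\Psi|^2+r^{-2}|D_\om\Psi|^2\big)\,dsd\om .
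\end{align*}
Lebesgue norms on $\cU$ and $B$ are taken with the volume of $g$. We write $\|\psi\|_{H^1}=\|\psi\|_{L^2}+\|D\psi\|_{L^2}$, time derivative included.

\begin{Prop}\label{prop:energy}
For any smooth connection with curvature $F$,
\begin{align}
\|G\|_{L^2(\cU)}+\Fl[G]^{\frac12}&\les\ell\big(\|G\|_{L^2(B)}+\|\dv G\|_{L^2(\cU)}+\|\dv{}^*G\|_{L^2(\cU)}\big),\label{eG}\\
\|\psi\|_{H^1(\cU)}+\Fl[\psi]^{\frac12}&\les\ell^2\big(\|\psi\|_{H^1(B)}+\|\cP\psi\|_{L^2(\cU)}+\||F||\psi|\|_{L^2(\cU)}\big).\label{epsi}
\end{align}
If $(A,\phi)$ solves \eqref{YMHg}, then
\begin{equation}\label{e0}
\ell^{-2}\big(\|F\|_{L^2(\cU)}+\|\phi\|_{H^1(\cU)}\big)+\Fl[F]^{\frac12}+\Fl[\phi]^{\frac12}\les\|F\|_{L^2(B)}+\|\phi\|_{H^1(B)} .
\end{equation}
\end{Prop}
\begin{proof}
Contract the energy momentum tensor of $G$ with $\pa_\tau$, and pair $r\cP\psi$ with $2D_\tau\Psi$. Each computation gives an identity
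\[
\pa_\tau\mathbf e-\pa_s\mathbf p+\dv_\om(\cdots)=\mathbf s-r^{-1}(\pa_\tau r)\,\mathbf k .
\]
For $G$ the terms are
\begin{gather*}
\mathbf e=r^2\big(\tfrac14|\alpha|^2+\tfrac14|\ab|^2+\tfrac12|\rho|^2+\tfrac12|\sigma|^2\big),\qquad \mathbf p=\tfrac14r^2(|\alpha|^2-|\ab|^2),\\
\mathbf k=r^2(|\rho|^2+|\sigma|^2),\qquad |\mathbf s|\les r\,\mathbf e^{\frac12}\big(|\dv G|+|\dv{}^*G|\big).
\end{gather*}
For $\psi$ they are
\begin{gather*}
\mathbf e=|D_\tau\Psi|^2+|D_s\Psi|^2+r^{-2}|D_\om\Psi|^2,\qquad\mathbf p=2\langle D_\tau\Psi,D_s\Psi\rangle,\qquad\mathbf k=2r^{-2}|D_\om\Psi|^2,\\
\mathbf s=-2r\langle D_\tau\Psi,\cP\psi\rangle+\langle F_\tau{}^\mu,\Psi\times D_\mu\Psi\rangle,\qquad|\mathbf s|\les r\,\mathbf e^{\frac12}\big(|\cP\psi|+|F||\psi|\big).
\end{gather*}
For a solution, $\mathbf s[F]=-r^2\langle F_\tau{}^\mu,J_\mu\rangle=-\mathbf s[\phi]$, so the sources cancel in the sum.

The $\mathbf k$ term has a favorable sign by \eqref{r}. The integral of $\mathbf e+\Theta'\mathbf p$ over the top is comparable to $\Fl$. Multiply the identity by $e^{-\tau/\ell}$ and integrate in $d\tau dsd\om$. Since $\tau\le\ell$,
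\[
\Fl+\ell^{-1}\int_{\cU}\mathbf e\les\int_B\mathbf e+\int_{\cU}|\mathbf s| .
\]
With the Cauchy-Schwarz inequality this proves \eqref{eG}, and it bounds $\Fl[\psi]$ and $\int_\cU\mathbf e[\psi]$.

It remains to pass between $\Psi$ and $\psi$. Hardy's inequality on the unit ball and \eqref{r} give $\int_B\mathbf e[\psi]\les\|\psi\|^2_{H^1(B)}$. Next integrate $L(s^{-1}|\Psi|^2)=-s^{-2}|\Psi|^2+2s^{-1}\langle\Psi,D_L\Psi\rangle$ over $\cU$. The term on the top has a favorable sign, so
\[
\int_\cU s^{-2}|\Psi|^2\les\int_Bs^{-1}|\Psi|^2+\int_\cU|D_L\Psi|^2\les\ell\int_B\mathbf e+\int_\cU\mathbf e ,
\]
by Hardy's inequality in $s$. Finally $r(|\psi|+|D\psi|)\les\mathbf e^{1/2}+\ell s^{-1}|\Psi|$ by \eqref{r}. This proves \eqref{epsi} and \eqref{e0}.
\end{proof}

\section{Parallel transport along backward light cones}\label{sec:cone}
Let $g$ be of type (M) or (H), and let $(A,\phi)$ solve \eqref{YMHg}. Both spaces are homogeneous, so a given point $q$ may be placed on the axis, at $\tau=T$. Its backward cone $\cN=\{\tau=T-s\}$ is parametrized by $(s,\om)\in[0,T]\times S^2$, and $D'=-D_{\Lb}$ is the covariant derivative in $s$ along $\cN$. We write $L^pL^{p'}$ for $L^p_sL^{p'}_\om$ with the measure $dsd\om$, and $L^p(\cN)$ for the space with the measure $r^2dsd\om$. Define
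\[
b=-F(\Lb,\cdot)|_{TS^2},\qquad \cK=(r^2\rho,r^2\sigma),\qquad j=r^2J_{\Lb},\qquad\Phi=r\phi .
\]
We regard $b$ as a $1$-form on the unit sphere, so $|b|=r|\ab|$ and $[D',D_\om]=b$. The $\Lb$ component of the Yang-Mills equation and the Bianchi identity read
\begin{equation}\label{constraint}
\mathcal Db=D'\cK+(j,0).
\end{equation}
Let $a$ solve $D'a=b$ with $a=0$ at $s=0$. For a unit vector $h_0$ in $V$ or $\mathfrak g$, let $h$ solve $D'h=0$ with $h=h_0$ at $s=0$. Then $|h|=1$ and $D_\om h=a\cdot h$. Put $Q=\Delta_\om h-r^2\rho\cdot h$.

\begin{Lem}[cf.\ \cite{KR,WYY}]\label{lem:rep}
For a smooth field $\psi$ with values in the same space as $h$,
\begin{equation}\label{rep}
4\pi\langle\psi(q),h_0\rangle=\mathbf I[\psi]+\int_0^T\!\!\int_{S^2}\big(r^{-1}\langle\psi,Q\rangle-r\langle\cP\psi,h\rangle\big)\,d\om ds,
\end{equation}
where $\mathbf I[\psi]=\int_{s=T}\langle D_L(r\psi),h\rangle\,d\om$. Moreover
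\begin{equation}\label{Q}
|Q(s,\om)|\les\int_0^s\big(|a||b|+|j|\big)(s',\om)\,ds' .
\end{equation}
\end{Lem}
\begin{proof}
With $\Psi=r\psi$ we have $D_{\Lb}D_L\Psi=r^{-2}\Delta_\om\Psi+\rho\cdot\Psi-r\cP\psi$. Differentiate $\int\langle D_L\Psi,h\rangle d\om$ in $s$ and integrate by parts on the sphere. The value of this integral at $s=0$ is $4\pi\langle\psi(q),h_0\rangle$, and \eqref{rep} follows.

Next, $Q=(\dv_\om a-r^2\rho)\cdot h+a^i\cdot a_i\cdot h$. By \eqref{constraint}, $D'(\dv_\om a-r^2\rho)=[b^i,a_i]+j$. Also $|a|^2\le2\int_0^s|a||b|$. This gives \eqref{Q}.
\end{proof}

The next proposition is the key estimate. No derivative of $F$ appears on its right side. The constant is polynomial, and $\cK$ enters only to the power $\frac12$.

\begin{Prop}\label{prop:L4}
Let $[s_0,s_1]\subset[0,T]$, and let $\tilde a$ solve $D'\tilde a=b$ with $\tilde a(s_0)=0$. Then, with all mixed norms taken over $[s_0,s_1]$,
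\[
\|\tilde a\|_{L^2L^4}\les(1+s_1-s_0)^{\frac32}\big(1+\|b\|^2_{L^2L^2}\big)\Big(1+\|\cK(s_0)\|_2^{\frac12}+\|\cK\|_{L^2L^2}^{\frac12}+\|j\|_{L^1L^{4/3}}\Big).
\]
\end{Prop}
\begin{proof}
Let $\mu=C_0(1+\|b\|^2_{L^2L^2})$ with $C_0\ge1$ to be chosen. Solve the damped equation
\[
(D'+\mu)c=b,\qquad c(s_0)=0 .
\]
Then $\|c(s)\|_2\le\mu^{-1/2}\|b\|_{L^2L^2}\le1$. Commuting with $\mathcal D$ and using \eqref{constraint},
\[
(D'+\mu)(\mathcal Dc-\cK)=-\mu\cK+(j,0)+O(|b||c|).
\]
Integrating along the generators, we get $\mathcal Dc=g_1+g_2$ with
\begin{align*}
|g_1(s)|&\les\int_{s_0}^se^{-\mu(s-s')}\big(|b||c|+|j|\big)\,ds',\\
|g_2(s)|&\le|\cK(s)|+e^{-\mu(s-s_0)}|\cK(s_0)|+\mu\int_{s_0}^se^{-\mu(s-s')}|\cK|\,ds' .
\end{align*}
The inequalities of Young and H\"older give
\[
\|g_1\|_{L^2L^{4/3}}\les\mu^{-\frac12}\big(\|b\|_{L^2L^2}\|c\|_{L^2L^4}+\|j\|_{L^1L^{4/3}}\big),\qquad
\|g_2\|_{L^2L^2}\les\|\cK\|_{L^2L^2}+\|\cK(s_0)\|_2 .
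\]
The connection on the sphere $\{s\}\times S^2$ has curvature $r^2\sigma\,d\om$. So Lemma \ref{lem:Hodge} applies with $\lambda(s)=1+\|\cK(s)\|_2+\|g_2(s)\|_2$, and gives $\|c(s)\|_4\les\|g_1(s)\|_{4/3}+\lambda(s)^{1/2}$. Taking the $L^2$ norm in $s$,
\[
\|c\|_{L^2L^4}\les C_0^{-\frac12}\|c\|_{L^2L^4}+\|j\|_{L^1L^{4/3}}+(1+s_1-s_0)^{\frac12}\big(1+\|\cK\|_{L^2L^2}+\|\cK(s_0)\|_2\big)^{\frac12}.
\]
Fix $C_0$ so large that the first term is absorbed. Finally $D'(\tilde a-c)=\mu c$, so $|\tilde a|\le|c|+\mu\int_{s_0}^s|c|$. Hence $\|\tilde a\|_{L^2L^4}\le(1+\mu(s_1-s_0))\|c\|_{L^2L^4}$.
\end{proof}

\section{The pointwise estimates}\label{sec:point}
We first prove a polynomial bound on $\mathbb R\times\mathbb H^3$, and then transfer it to the ball.

\begin{Prop}\label{prop:H}
Let $(A,\phi)$ be a smooth solution of \eqref{YMHg} on $[0,\infty)\times\mathbb H^3$, and let $q=(T,o)$. Let $B\subset\{\tau=0\}$ be the ball of radius $T+1$ about $o$, and put
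\[
n_k=\|\phi\|_{L^2(B)}+\sum_{l\le k}\|D^l\cF\|_{L^2(B)} .
\]
Then, with $N$ absolute,
\[
|\phi(q)|\le C(1+T+n_0)^Nn_1,\qquad|\cF(q)|\le C(1+T+n_0)^Nn_2 .
\]
\end{Prop}
\begin{proof}
The letter $P$ denotes a quantity $C(1+T+n_0)^N$, where $C$ and $N$ may increase from line to line. Let $\cU$ be the causal past of $q$ in $\{\tau\ge0\}$, and $M=\sup_\cU|\cF|$. The ball associated with any $q'\in\cU$ lies in $B$. So every estimate proved at $q$ also holds at $q'$, with the same $P$, $n_k$ and $M$.

\smallskip\noindent\emph{Step 1: the cone.} By \eqref{e0} with $\Theta=T-s$,
\[
\|b\|_{L^2L^2}+\|D'\Phi\|_{L^2L^2}+\|r^{-1}\cK\|_{L^2L^2}+\|r^{-1}D_\om\Phi\|_{L^2L^2}\les n_0 .
\]
By skew-symmetry $j=-\Phi\times D'\Phi$. Integrating from the vertex and using Hardy's inequality and \eqref{Q},
\begin{equation}\label{L1}
\|a(s)\|_2+\|\Phi(s)\|_2\les s^{\frac12}n_0,\qquad\|s^{-1}\Phi\|_{L^2L^2}\les n_0,\qquad\|Q(s)\|_1\les sn_0^2 .
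\end{equation}
We will use the Sobolev inequality
\begin{equation}\label{Lad}
\|\Phi\|_4^2\les\|\Phi\|_2\big(\|\Phi\|_2+\|D_\om\Phi\|_2\big).
\end{equation}
Since $\|\phi\|^4_{L^4(\cN)}=\int r^{-2}\|\Phi\|_4^4ds$, these bounds give
\begin{equation}\label{tan}
\|\Ft\|_{L^2(\cN)}+\|\phi\|_{L^2(\cN)}+\|\phi\|_{L^4(\cN)}\le Pn_0 .
\end{equation}
On the interval $[0,s]$ we have $r\le e^s$. There $\|\cK\|_{L^2L^2}\le Pe^s$, and $\|\Phi\|_{L^2L^4}+\|j\|_{L^1L^{4/3}}\le Pe^{s/2}$ by \eqref{Lad}. Proposition \ref{prop:L4} with $s_0=0$ gives $\|a\|_{L^2L^4}\le Pe^{s/2}$ on this interval. By \eqref{Q},
\begin{equation}\label{L43}
\|Q(s)\|_{4/3}\le Pe^{s/2}.
\end{equation}

We claim that for every $0<\delta\le1$ and every function $w\ge0$ on $\cN$,
\begin{equation}\label{kernel}
\iint\coth s\,\Big(|Q|+r^2\big(|\Ft|+|\phi|+|\phi|^2\big)\Big)w\,d\om ds\le P\delta^{\frac12}\sup w+P\delta^{-\frac32}\big(\|w\|_{L^2(\cN)}+\|w\|_{L^4(\cN)}\big).
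\end{equation}
For $s\le\delta$, use \eqref{L1} for $Q$. For the other terms use \eqref{tan} and $\|\coth s\|_{L^2(\cN\cap\{s\le\delta\})}\les\delta^{1/2}$. For $s\ge\delta$, the terms without $Q$ follow from \eqref{tan} and $\coth s\les\delta^{-1}$. For the term with $Q$, use \eqref{L43}, the identity $\|w\|_4=r^{-1/2}\|w\|_{L^4(r^2d\om)}$, and $e^{s/2}r^{-1/2}\coth s\les\delta^{-3/2}$.

\smallskip\noindent\emph{Step 2: the Higgs field.} Let $S_T=\cN\cap\{\tau=0\}$, with the measure $r^2d\om$. Since $r$ is increasing, integration over $T\le s\le T+1$ gives $\|\psi\|_{L^2(S_T)}\les\|\psi\|_{H^1(B)}$ uniformly in $T$. Sobolev's inequality on unit balls gives $|\phi|\les n_1$ and $|\cF|\les n_2$ on $S_T$. As $\cosh s\le r+1$,
\begin{equation}\label{lin}
|\mathbf I[\psi]|\les\|D\psi\|_{L^2(S_T)}+\|\psi\|_{L^2(S_T)}+\sup_{S_T}|\psi| .
\end{equation}
Thus $|\mathbf I[\phi]|\les n_1$. Apply \eqref{rep}, \eqref{kernel} and \eqref{tan} with $\psi=\phi$ and $w=|\phi|$ at each point of $\cU$:
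\[
\sup_\cU|\phi|\le Cn_1+P\delta^{\frac12}\sup_\cU|\phi|+P\delta^{-\frac32}n_0 .
\]
Choosing $P\delta^{1/2}=\frac12$, we obtain $\sup_\cU|\phi|\le Pn_1$.

\smallskip\noindent\emph{Step 3: the transversal components.} The region $\cU$ is foliated by cones with vertices on the axis. By \eqref{e0} and \eqref{tan},
\[
\|\cF\|_{L^2(\cU)}+\|\phi\|_{L^2(\cU)}+\|\phi\|_{L^4(\cU)}\le Pn_0 .
\]
For $\psi=D_\tau\phi$, equation \eqref{Killing} gives $|\cP\psi|+|F||\psi|\les M(|\cF|+|\phi|^2)$. By \eqref{epsi} and $D_\tau D_\mu\phi=D_\mu\psi+F_{\tau\mu}\cdot\phi$,
\[
\|D_\tau D\phi\|_{L^2(\cU)}\le P(n_1+M).
\]
For $G=D_\tau F$, differentiating the Yang-Mills and Bianchi equations gives
\[
|\dv G|+|\dv{}^*G|\les M|\cF|+|\phi||D_\tau D\phi| .
\]
By \eqref{eG} and Step 2, $\|D_\tau\cF\|_{L^2(\cU)}\le P(1+n_1)(n_1+M)$. Now integrate $\pa_\tau|\cF|^2$ over $\cU$. Since $n_0(1+n_1)\le n_1(1+n_0)$,
\begin{equation}\label{trace}
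\|\cF\|^2_{L^2(\cN)}\le n_0^2+2\|\cF\|_{L^2(\cU)}\|D_\tau\cF\|_{L^2(\cU)}\le Pn_1(n_1+M).
\end{equation}

\smallskip\noindent\emph{Step 4: reduction to scalar waves.} Let $Y$ be one of the three coordinate functions on $S^2$, and put $y=Y\sinh s$ and $y_0=\cosh s$. The Hessians of these functions on $\mathbb H^3$ are $y$ and $y_0$ times the metric. Hence $Z=y_0\nabla y-y\nabla y_0$ is a Killing field. Explicitly,
\[
\nabla y=Y\cosh s\,\pa_s+r^{-1}\nabla_\om Y,\qquad Z=Y\pa_s+\coth s\,\nabla_\om Y,
\]
and $|\nabla y|+|Z|+|\nabla Z|\les\cosh s$. At $o$, the three vectors $\nabla y=Z$ form an orthonormal basis. Let $E$ and $H$ be the electric and magnetic parts of $F$, as $1$-forms on $\mathbb H^3$. Then the values at $q$ of
\[
\psi=D_\tau\phi,\quad D_Z\phi,\quad E(\nabla y),\quad H(\nabla y)
\]
are the components of $\cF(q)$. For a $1$-form $\xi$ on $\mathbb H^3$ depending on $\tau$, the formula for the Hessian gives
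\[
\cP\big(\xi(\nabla y)\big)=\big((\Box_A+2)\xi\big)(\nabla y)+2y\,D^i\xi_i .
\]
Also $D^iE_i=-J_\tau$ and $D^iH_i=0$. By \eqref{wave}, \eqref{Killing} and \eqref{null}, each $\psi$ in the list satisfies
\begin{equation}\label{scalars}
|\psi|\les\cosh s\,|\cF|,\qquad|\cP\psi|\les\cosh s\,|\cF|\big(|\Ft|+|\phi|+|\phi|^2\big).
\end{equation}

We claim that $|\mathbf I[\psi]|\le Pn_2$. For $\psi=D_\tau\phi$, and for all $\psi$ when $T\le1$, this follows from \eqref{lin}. Let $T\ge1$. We have
\[
rD_Z\phi=rYD_s\phi+D_{\nabla_\om Y}(y_0\phi),\qquad rE(\nabla y)=Y\coth s\;r^2\rho+E(\nabla_\om Y),
\]
and the same formula for $H$ with $\pm\sigma$ in place of $\rho$. The outgoing analogue of \eqref{constraint} is
\[
D_L(r^2\rho)=-\dv_\om F(L,\cdot)-r^2J_L,\qquad D_L(r^2\sigma)=\curl_\om F(L,\cdot).
\]
Therefore, on $S_T$, $D_L(r\psi)$ is the sum of a remainder $O(r|D\cF|+r|\cF|+r^2|\cF||\phi|)$ and one of the terms
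\[
D_{\nabla_\om Y}D_L(y_0\phi),\qquad -Y\coth s\,\dv_\om F(L,\cdot),\qquad \pm Y\coth s\,\curl_\om F(L,\cdot).
\]
Each of these is one angular derivative of a quantity of size $r(|\cF|+|\phi|)$. We integrate it by parts in $\mathbf I[\psi]$ and use $D_\om h=a\cdot h$. With $L^2=L^2(S_T)$,
\[
|\mathbf I[\psi]|\les\big(1+\|a(T)\|_2\big)\big(\|\cF\|_{L^2}+\|\phi\|_{L^2}\big)+\|D\cF\|_{L^2}+\|\cF\|_{L^2}\|\phi\|_{L^2}\le Pn_2 .
\]

\smallskip\noindent\emph{Step 5: conclusion.} Combine \eqref{rep}, \eqref{scalars} and \eqref{kernel} with $w=|\cF|$, at each point of $\cU$. By \eqref{trace} and $\|\cF\|^2_{L^4(\cN)}\le M\|\cF\|_{L^2(\cN)}$,
\[
M\le Pn_2+P\delta^{\frac12}M+P\delta^{-\frac32}n_1^{\frac14}(n_1+M)^{\frac34}.
\]
Choose $P\delta^{1/2}=\frac14$ and apply Young's inequality to the last term. This gives $M\le Pn_2$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:ball}}
Use the ball chart. The given point $q$ has
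\[
T=\tau(q)\le\tau(q)+s(q)=\log(2R/v_*-1).
\]
The ball $B$ of Proposition \ref{prop:H} lies in $\{s\le\tau(q)+s(q)+1\}$. On the initial slice $w:=R-|y|=2R/(1+e^s)$, so $B\subset\{w\ge v_*/3\}$.

On that slice $\pa_\tau=\Omega\pa_t$ and $\Omega\approx w$. The factorization $4R^2\Omega^2=((R-t)^2-|x|^2)((R+t)^2-|x|^2)$ shows that $|\pa^k\log\Omega|\les w^{-k}$ there, for $1\le k\le3$. Converting the covariant derivatives of $g$ into those of $m$, we find
\[
n_k^2\les I_k+\int_{w\ge v_*/3}w^{-1}|\phi|^2dy .
\]
The part of the last integral with $|y|\le R/2$ is $\les I_0$. For $R/2\le|y|\le R-v_*/3$ and $R/4\le r_0\le R/2$, integration along a ray gives
\[
|\phi(y)|^2\les|\phi(r_0\om)|^2+\log\frac{3R}{v_*}\int_{R/4}^{R-v_*/3}w|D\phi|^2\,d|y|,\qquad\om=y/|y| .
\]
Average in $r_0$ and integrate against $w^{-1}dy$. We obtain $n_k^2\les I_k\log^2(3R/v_*)$. The theorem now follows from Proposition \ref{prop:H} and \eqref{equiv}.\qed

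\section{Proof of Theorem \ref{thm:gamma}}\label{sec:gamma}
Part (i) follows from Theorem \ref{thm:ball}, because $I_k(v_*/3)\le C(R,\ga)\,v_*^{-\max\{\ga-1,0\}}\cE^R_{k,\ga}$.

For (ii) we rescale to $R=1$ and write $\cE_k=\cE^1_{k,\ga}$. Since $v_*\le1-t$, we may decrease $\ep$. Implicit constants now depend on $\ga$ and $\ep$, and $P$ denotes $C(1+\cE_0)^N$ with $C,N$ depending on $\ga,\ep$. Fix $q=(t_0,x_0)$ and let $\nu=v_*(q)$. We use Section \ref{sec:cone} for type (M), centered at $q$. Thus $r=s$ and $(t,x)=(t_0-s,x_0+s\om)$ on $\cN$, and null components refer to this center. On $\cN$ put
\[
\vartheta=\frac{1-t_0}{1-t}\le1,\qquad\beta=s\big(|\ab|+|x|^{-1}|D_{\Lb}(|x|\phi)|\big),\qquad\mathcal G=s\big(|\rho|+|\sigma|+|x|^{-1}|D_e(|x|\phi)|\big).
\]
Then $v_*\ge\nu$, $|b|\le\beta$, $|j|\les\beta|\Phi|$ and $s|\Ft|\les\beta+\mathcal G+|x|^{-1}|\Phi|$. Let
\[
\varpi=v_*^{\frac{1+\ga}2+\ep}(1-t)^{1-\ep},\qquad c=\tfrac12(1-\ga-\ep)>0 .
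\]
We quote the following from \cite[Propositions 3.1--3.3, Lemmas 5.2 and 5.1]{WYY}, in that order:
\begin{gather}
\iint\big(s^\ga\beta^2+v_*^\ga\mathcal G^2\big)\,d\om ds\les\cE_0,\qquad\|\Phi(s)\|_2\les\cE_0^{\frac12}s^c,\qquad\||x|^{-1}\Phi(s)\|_1\les\cE_0^{\frac12}s^{c-1},\label{W1}\\
\int_{S^2}(\vartheta/v_*)^\ga\,d\om\les s^{-\ga},\label{W2}\\
\varpi(q)\int_{S^2}\big(t_0|D\cF|+|\cF|\big)(0,x_0+t_0\om)\,d\om\le P\cE_2^{\frac12},\qquad|\phi(0,x)|\le P\cE_1^{\frac12}.\label{W3}
\end{gather}
In the first bound we have replaced their weight $(1-t-\min\{|x|,|x_0|\})^\ga$ by the smaller $s^\ga$.

Let $M=\sup\varpi|\cF|$ over $\{v_*\ge\nu_0\}$, where $\nu_0>0$ is arbitrary, and take $q$ in this set. On $\cN$ we have $\varpi(q)/\varpi\le\vartheta^{\ga/2}(\vartheta\nu/v_*)^{1/2}$. Apply \eqref{rep} to the Cartesian components of $\cF$. By \eqref{wave}, \eqref{null} and \eqref{W3},
\begin{equation}\label{main6}
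\varpi(q)|\cF(q)|\le P\cE_2^{\frac12}+CM\,\Xi,\qquad\Xi=\iint\vartheta^{\frac\ga2}\Big(\frac{\vartheta\nu}{v_*}\Big)^{\frac12}W\,d\om ds,
\end{equation}
where $W=s^{-1}|Q|+s|\Ft|+s^{-1}|\Phi|^2$. We show that $\Xi$ is small when $\nu$ is polynomially small.

\begin{Lem}\label{lem:cap}
If $0<\delta\le\frac12$ and $\nu\le\delta^2/2$, then $\Xi\les(1+\cE_0)\delta^{c/2}+P\delta^{-4}\nu^{(1-\ga)/4}$.
\end{Lem}
\begin{proof}
By \eqref{W1} and \eqref{Q},
\begin{equation}\label{near}
\|a(s)\|_2\le\int_0^s\|\beta\|_2\,ds'\les\cE_0^{\frac12}s^c,\qquad\|Q(s)\|_1\les\cE_0s^{2c}.
\end{equation}
Using also \eqref{W2} and the Cauchy-Schwarz inequality for the term $\mathcal G$, we get
\[
\iint_{s\le d}\vartheta^{\frac\ga2}W\,d\om ds\les(1+\cE_0)d^c\qquad(0<d\le1).
\]
Take $d=\delta$ and $d=1$. The regions $\{s\le\delta\}$ and $\{\vartheta\nu\le\delta v_*\}$ then contribute $\les(1+\cE_0)\delta^c$ to $\Xi$.

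Suppose the remaining region is not empty. On it, $\vartheta\ge\delta$, $v_*\le\nu/\delta$ and $1-t\ge s\ge\delta$. Hence $1-t_0\ge\delta^2$ and $|x_0|=1-t_0-\nu\ge\delta^2/2$. If $\theta$ is the angle between $\om$ and $x_0$, then
\[
v_*\ge s+|x_0|-|x_0+s\om|\ge s|x_0|(1-\cos\theta).
\]
So the region lies in $[\delta,t_0]\times\Sigma$, where $\Sigma\subset S^2$ is a cap of area $|\Sigma|\les\nu\delta^{-4}$.

The ordinary energy on the base of the cone is $\les\nu^{-\ga}\cE_0$. The usual energy identity therefore gives $\|s\Ft\|_{L^2L^2}\le P\nu^{-\ga/2}$, and in particular the same bound for $\cK$ and $D_\om\Phi$. By \eqref{Lad} and \eqref{W1}, $\|\Phi\|_{L^2L^4}\le P\nu^{-\ga/4}$. H\"older's inequality on $\Sigma$ now yields
\[
\int_\delta^{t_0}\!\!\int_\Sigma\big(s|\Ft|+s^{-1}|\Phi|^2\big)\,d\om ds\le P\delta^{-1}|\Sigma|^{\frac12}\nu^{-\frac\ga2}\le P\delta^{-3}\nu^{\frac{1-\ga}2}.
\]
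For $Q$, choose $s_0\in[\delta/2,\delta]$ with $\|\cK(s_0)\|_2\le P\delta^{-1/2}\nu^{-\ga/2}$. On $[s_0,t_0]$ we have $\|\beta\|_{L^2L^2}\le P\delta^{-1/2}$, and so $\|j\|_{L^1L^{4/3}}\le P\delta^{-1/2}\nu^{-\ga/4}$. Proposition \ref{prop:L4} gives $\|\tilde a\|_{L^2L^4}\le P\delta^{-3/2}\nu^{-\ga/4}$. Split the integral in \eqref{Q} at $s_0$, and use $|a|\le|a(s_0)|+|\tilde a|$ on the second part. With \eqref{W1} and \eqref{near} we find, for $s\ge\delta$,
\[
\|Q(s)\|_{L^1(\Sigma)}\les\cE_0\delta^c+|\Sigma|^{\frac14}\|\beta\|_{L^2L^2}\big(\|\tilde a\|_{L^2L^4}+\|\Phi\|_{L^2L^4}\big)\les\cE_0\delta^c+P\delta^{-3}\nu^{\frac{1-\ga}4}.
\]
Integration against $s^{-1}ds$ over $[\delta,t_0]$ costs a factor $\log(1/\delta)$, and the lemma follows.
\end{proof}

Choose first $\delta$ and then $\eta$, with $\delta^{-1}+\eta^{-1}\le P$, so that $C\Xi\le\frac12$ in \eqref{main6} whenever $\nu\le\eta$. At points with $v_*\ge\eta$, part (i) gives $\varpi|\cF|\le P\cE_2^{1/2}$. Thus $M\le P\cE_2^{1/2}+M/2$. Letting $\nu_0\to0$ proves the estimate for $\cF$.

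Finally, integrate $D_t\phi$ from the initial slice and use \eqref{W3}:
\[
|\phi(t,x)|\le P\cE_2^{\frac12}\Big(1+\int_0^\infty z^{-\frac{1+\ga}2-\ep}(1-t+z)^{\ep-1}dz\Big)\le P\cE_2^{\frac12}(1-t)^{-\frac{1+\ga}2}.
\]
This completes the proof of Theorem \ref{thm:gamma}.\qed

\section{Proof of Theorem \ref{thm:Mink}}\label{sec:Mink}
We first treat the exterior region by Theorem \ref{thm:ball}, using balls that nearly avoid the origin. The resulting bound lets us carry two derivatives up to a hyperboloid. In its future we apply Proposition \ref{prop:H}.

\smallskip\noindent\emph{Step 1: the region $t-|x|\le2$.} Write $x=|x|\om$. Let $\mathcal B$ be the ball whose diameter is the segment from $-3\om$ to $2v_+\om$. Its radius is $R=v_++\frac32$, and $x$ lies on this diameter at signed distance $\xi=|x|-v_++\frac32$ from the center. We have
\[
R-t-\xi=v_++1,\qquad R+t+\xi=v_++2,\qquad R-t+\xi=3-t+|x|\approx u_+,\qquad R+t-\xi\approx v_+ .
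\]
So $(t,x)$ lies in the domain of dependence of $\mathcal B$, with $v_*\ge1$. The weights of Theorem \ref{thm:ball} attached to the null directions $\pa_t+\om\cdot\nabla$ and $\pa_t-\om\cdot\nabla$ are comparable to $v_+$ and $u_+$ respectively.

For $y\in\mathcal B$ we have $\operatorname{dist}(y,\pa\mathcal B)\le3+|y|$, $|y|\le3v_+$ and $\langle y\rangle\les R$. Hence $I_2\les\mathcal A(3v_+)$. Theorem \ref{thm:ball} gives the desired estimate in this region, with $\mathcal A(3v_+)$ on the right.

\smallskip\noindent\emph{Step 2: energy estimates up to a hyperboloid.} Now fix $q=(t_0,x_0)$ with $t_0-|x_0|\ge2$. Let $\Pi$ denote any quantity $C(\log(1+v_+)+\mathcal A(100v_+))^N$, with $v_+$ evaluated at $q$. Put $\theta_*=\log(t_0+|x_0|)+3$ and
\[
\cH=\{t\pm|x|=e^{\pm\theta}:\ 0\le\theta\le\theta_*\},\qquad\cU=\{0\le t\le\langle x\rangle,\ t+|x|\le e^{\theta_*}\}.
\]
We use the global chart, of type (X). In it, $\cU$ is a region as in Section \ref{sec:energy}, with $\ell=\operatorname{arsinh}e^{\theta_*}\le\Pi$, and $\cH$ is part of its top.

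Let $S=t\pa_t+x\cdot\nabla$, and let $\mathcal L_S$ be the gauge covariant Lie derivative. For $k\le2$ define
\[
\phi_k=(D_S+1)^k\phi,\qquad\hat\phi_k=\Omega\phi_k,\qquad F_k=\mathcal L_S^kF,\qquad U_k=|F_k|_g+|D\hat\phi_k|_g+|\hat\phi_k| .
\]
By Step 1 and \eqref{equiv}, $U_0\le\Pi$ on $\cU$. Since $|S|_g\les1$, we have $|\hat\phi_k|\les U_{k-1}$. In the flat metric, $[\mathcal L_S,D_\mu]=S^\nu F_{\nu\mu}$, and
\begin{align*}
\Box_A(D_S+1)\psi&=(D_S+3)\Box_A\psi+2S^\mu F_{\nu\mu}\cdot D^\nu\psi+J(S)\cdot\psi,\\
(\dv\mathcal L_SG)_\mu&=\big((\mathcal L_S+2)\dv G\big)_\mu-S^\lambda[F_\lambda{}^\nu,G_{\nu\mu}] .
\end{align*}
The second identity also applies to ${}^*G$, as $\mathcal L_S$ commutes with the star on $2$-forms.

Apply these identities once and twice, and convert to the metric $g$. Every term has the correct conformal weight, so it is bounded by the product of the $g$-norms of its factors. In each term all factors but one are $\les U_0$. The remaining factor is $\les\sum_{i<k}U_i$, except in the term $\phi\times D\phi_k$ of $\dv F_k$. Thus, for $k=1,2$,
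\[
|\cP\hat\phi_k|+|F||\hat\phi_k|\le\Pi\sum_{i<k}U_i,\qquad|\dv F_k|+|\dv{}^*F_k|\le\Pi\Big(|D\hat\phi_k|+\sum_{i<k}U_i\Big).
\]
At $t=0$ we have $\Omega=\langle x\rangle$ and $U_k\les\langle x\rangle|\phi|+\sum_{l\le k}\langle x\rangle^{2+l}|D^l\cF|$. Hence $\|U_k\|_{L^2(B)}^2\les\mathcal A(e^{\theta_*})\le\Pi$. We now use \eqref{e0} for $k=0$. Then, for $k=1$ and $k=2$ in turn, we use \eqref{epsi} followed by \eqref{eG}. The result is
\begin{equation}\label{fluxH}
\|U_k\|_{L^2(\cU)}+\Fl[F_k]+\Fl[\hat\phi_k]\le\Pi,\qquad k\le2 .
\end{equation}

\smallskip\noindent\emph{Step 3: change of chart.} In the interior chart, $\cH$ is the ball of radius $\theta_*$ in the initial slice. We claim that the fluxes in \eqref{fluxH} dominate the energies $\int_\cH\mathbf e\,d\theta d\om$ of that chart.

Put $z_\pm=e^{\pm\theta}$. Along $\cH$, the quantities of the global chart satisfy
\[
(1\pm\Theta')\,ds=\frac{z_\pm}{\langle z_\pm\rangle}\,d\theta,\qquad r^{-2}ds=\frac{z_+\langle z_-\rangle+z_-\langle z_+\rangle}{2\sinh^2\theta}\,d\theta\ge\frac{d\theta}{\sinh^2\theta}.
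\]
Its null vectors $L,\Lb$ are $\langle z_\pm\rangle/z_\pm\ge1$ times those of the interior chart. The quantities $r\hat\phi_k=|x|\phi_k$, $r^2\rho(F_k)$ and $r^2\sigma(F_k)$ are the same in both charts. This proves the claim.

From now on we work in the interior chart and drop the hat. There $\pa_\tau=S$ and $\Omega=e^\tau$, so $F_k$ and $\phi_k$ become $D_\tau^kF$ and $D_\tau^k\phi$. By the claim and Hardy's inequality in $\theta$,
\[
\|D_\tau^kF\|_{L^2(\cH)}+\|D_\tau^k\phi\|_{H^1(\cH)}\le\Pi,\qquad k\le2 .
\]
Since $z_\pm\le\langle z_\pm\rangle$, Step 1 and \eqref{equiv} also give $|\cF|+|\phi|\le\Pi$ on $\cH$. Commuting $D_\tau$ with $D$, we conclude that $\|D_\tau^k\cF\|_{L^2(\cH)}\le\Pi$ for $k\le2$.

\smallskip\noindent\emph{Step 4: the interior region.} Let $\bar D$ and $\bar\Delta$ be the covariant derivative and Laplacian on $\mathbb H^3$. By \eqref{wave}, $|\Box_A\cF|\le\Pi|\cF|$ on $\cH$, so $\|\bar\Delta\cF\|_{L^2(\cH)}\le\Pi$. For a tensor $\xi$ and a cutoff $\chi$ with $|\chi|+|\nabla\chi|\les1$, integration by parts gives
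\[
\|\chi\bar D\xi\|\les\|\bar\Delta\xi\|+\|\xi\|,\qquad\|\chi\bar D^2\xi\|\les\|\bar\Delta\xi\|+(1+\sup_\cH|F|)\big(\|\bar D\xi\|+\|\xi\|\big),
\]
with $L^2$ norms over the support of $\chi$. For the second inequality, write $\bar D_i\bar D_j\xi=\bar D_j\bar D_i\xi+[\bar D_i,\bar D_j]\xi$ in one factor of $|\bar D^2\xi|^2$ before integrating by parts; then no derivative of the curvature occurs. It follows that $\bar D\cF$ and $\bar D^2\cF$ have $L^2$ norm at most $\Pi$ on $\{\theta\le\theta_*-2\}$.

The field equations express $D_\tau\cF$ as a linear combination, with parallel coefficients, of $\bar D\cF$, $\phi$, $J$ and $F\cdot\phi$. So the mixed derivatives $\bar DD_\tau\cF$ and $D_\tau\bar D\cF$ obey the same bound.

The ball of Proposition \ref{prop:H} for the point $q$ lies in $\{\theta\le\tau(q)+s(q)+1\}=\{\theta\le\theta_*-2\}$. Thus $n_2\le\Pi$, while $T=\tau(q)\le\log v_+$. That proposition gives $|\phi(q)|+|\cF(q)|\le\Pi$ in the interior chart. Since $t_0+|x_0|\approx v_+$ and $t_0-|x_0|\approx u_+$, the first assertion of the theorem follows from \eqref{equiv}. The second follows because its hypothesis implies $\mathcal A(\lambda)\les K^2\log(2+\lambda)$.\qed

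\end{document}
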